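# Fully Dynamic Reachability in Planar Digraphs in Polylogarithmic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized data structure that maintains a planar digraph under edge insertions and deletions and answers reachability queries between arbitrary pairs of vertices. Every operation takes $\log^{O(1)} n$ expected amortized time, and the answers are correct with high probability. The operations arrive online, no embedding is prescribed, and the only requirement is that the graph stays planar. The best previous bounds were $O(n^{0.664})$ in this setting, $\widetilde O(\sqrt n)$ for a fixed embedding, and $O(n^{0.49})$ offline.

## 1 Introduction

A dynamic graph algorithm answers queries about a graph whose edges change over time. It is *fully dynamic* if it accepts both insertions and deletions, and *decremental* if it accepts only deletions. For undirected connectivity, polylogarithmic time per operation has long been available [10]. Directed problems have been far more resistant. Italiano, Karczmarz, Łącki and Sankowski [14] obtained polylogarithmic amortized bounds for decremental single-source reachability and strong connectivity in planar digraphs, and hoped that such bounds would follow for other directed problems. Near-linear total time for these two decremental problems was later achieved in all digraphs [3].

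We study *fully dynamic reachability*, where a query names two vertices $u,v$ and asks whether the current graph has a path from $u$ to $v$. For static planar digraphs the problem is solved optimally [12, 25]. For dynamic ones, Subramanian [22] obtained $\widetilde O(n^{2/3})$ time per operation in 1993. Diks and Sankowski [5] obtained $\widetilde O(\sqrt n)$ when insertions respect the embedding. In 2016 Dahlgaard asked whether $n^{1/2-\Omega(1)}$ is possible (see [18]). Very recently, Karczmarz and Włodarczyk [18] reached $O(n^{0.664})$ in the general setting, and $O(n^{0.49})$ when all operations are known in advance.

Polylogarithmic bounds were known only in restricted cases. These include acyclic plane graphs with one source and one sink [13, 23, 24], certain single-source acyclic graphs [20], and static graphs with a single failure [15]. Even with deletions only, the known trade-off is $\widetilde O(n^2/t)$ total update time for $\widetilde O(\sqrt t)$ query time [17].

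We show that any sequence of $q$ planarity-preserving updates and reachability queries on an $n$-vertex planar digraph can be processed online in $(n+q)\log^{O(1)}n$ expected time (Theorem 7.5). Each answer is correct with high probability, also against an adaptive adversary. A lower bound of $\Omega(\log n)$ per operation holds already for paths [19]. Our exponent of the logarithm is large, and we do not try to optimize it.

**Overview.** A natural plan is to keep a hierarchy of sparsifiers for fewer and fewer terminals, as in [4]. The obstacle is that a planar digraph preserving reachability among $k$ terminals may need $\Omega(k^2)$ vertices [8, 18].

We therefore reduce the number of *singularities* instead of the number of vertices. In Section 3 the terminals are pendant sources and sinks. We repeatedly delete all other sources and sinks and contract the faces bounded by directed cycles. The resulting *core* may be large. However, a discrete Poincaré–Hopf formula (cf. [7]) shows that edge directions alternate more than twice around only $O(k)$ of its vertices and faces.

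In Section 4 we describe the core by two plane maps of size $O(k)$. They generalize the two linear orders used for planar $st$-graphs by Kameda [16] and by Tamassia and Preparata [23]. The two maps may cross each other very often, and we never store their crossings. In Section 5 we show that giving up a terminal changes both maps by local moves, which resemble cancellations in Morse theory. The only global information needed is a few winding numbers. As in [14], duality is essential: it lets one procedure handle both dead ends and directed cycles.

One terminal may cause many moves. In Section 6 we prove that the amortized number is $O(\log^2 k)$. In Section 7 we give up terminals in random independent batches and propagate changes through the resulting hierarchy, in the spirit of dynamic tree contraction [1]. Section 8 lists consequences. Section 9 supplies the winding numbers, using the logarithmic method [2].

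## 2 Preliminaries

A plane digraph is given by the cyclic order of half-edges at each vertex. Loops and parallel edges are allowed. Each connected component is drawn on its own sphere. The notation $\widetilde O(\cdot)$ hides polylogarithmic factors.

**Ports, Links and Cells.** Draw an edge pointing north and put a *node* at its midpoint. The node has four *ports*, NW, NE, SE and SW, which face the four corners at the edge. For each corner, join the two ports facing it by a *link*. This gives the medial graph. Its faces are called *cells*, and there is one for each vertex and each face of the digraph.

A link is a *top* link (NW–NE, both edges enter the corner), a *bottom* link (SW–SE, both leave it), a *west* link (NW–SW) or an *east* link (NE–SE). Top and bottom links are *owned* by their face. West and east links are owned by their vertex.

*Deleting* an edge replaces its node by two arcs so that the west and east cells are joined. *Contracting* it joins the north and south cells. We keep the result on the same sphere. A cell may then have several boundary components, which we call *rings*, and a ring may have no nodes. Each vertex cell still counts as one vertex. A sphere that consists of a single cell is discarded.

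**The Index.** A cell owns an even number $2j$ of links on each of its rings, and $j$ is the *order* of the ring. A ring of order $0$ is *empty*. On any other ring, the owned links split the edges into $2j$ *blocks*. At a vertex these are alternately *in-blocks* and *out-blocks*. At a face they are directed paths from a bottom link to a top link, called *sides*. The *index* of a cell $c$ is
$$\operatorname{ind}(c)=2-\sum_{\text{rings of }c}(1+\text{order}).$$
A cell of index $1$ is a *pole*: a source, a sink, a cyclically directed face, or a disc without edges. A cell of index $0$ is *regular*: a disc of order $1$, or an annulus with two empty rings. All other cells are *saddles*.

**Fact 2.1.** *The indices on a sphere sum to $2$. Hence, if there are $k$ poles, the saddles have $O(k)$ rings and blocks in total.*

*Proof.* Euler's formula gives $\sum_c(2-\#\text{rings}(c))=2+|E|$. There are $2|E|$ links, so the orders sum to $|E|$. A saddle $c$ has $O(|\operatorname{ind}(c)|)$ rings and blocks. ∎

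**Rays.** A *NW ray* is a walk in the medial graph that leaves every node through its NW port. We draw it just off each link, in the cell that does not own the link. It follows the directed path that always takes the leftmost outgoing edge, and it circles forever if it meets a sink. The other three kinds of rays are defined in the same way.

Every ray ends in a cycle, called an *orbit*. No edge leaves a leftmost path to the left. So an orbit, pushed off the vertices, is crossed by edges in one direction only. This direction is left to right for NW and SW orbits, and right to left for NE and SE orbits.

**Symmetry.** The definitions above are invariant under the symmetries of the compass, and a quarter turn is planar duality. These symmetries permute the four kinds of poles with edges. We describe every construction for a sink only.

**Standard Tools.** We use dynamic connectivity and minimum spanning forests [10], dynamic trees and Euler tours [21], and persistence [6]. All of them are deterministic and take $\widetilde O(1)$ amortized time per operation. An edge update changes a minimum spanning forest in $O(1)$ edges.

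## 3 The Splice Reachability Problem

A *splice* [9] exchanges the successors of two half-edges in the cyclic orders. It splits a vertex or merges two vertices. In the *splice reachability problem*, a plane digraph undergoes splices that keep it plane, and isolated edges are created and removed. A query asks whether one vertex reaches another.

**Lemma 3.1.** *Fully dynamic planar reachability reduces to splice reachability with $\widetilde O(1)$ amortized overhead.*

*Proof.* Holm and Rotenberg [11] maintain an embedding of a fully dynamic planar graph in $O(\log^3 n)$ amortized time. They insert edges across faces and otherwise change the embedding only by *flips*, of which there are $\widetilde O(1)$ per update, amortized. A flip cuts out a subgraph at one or two vertices and glues it back, possibly mirrored.

Give each vertex a private pendant edge that identifies it. Maintain the embedded graph together with a disjoint mirror image. Dynamic connectivity keeps track of which copy of each component is the mirrored one. To perform a flip, cut the subgraph out of both copies and glue the two pieces back, exchanging them if the flip mirrors. This takes $O(1)$ splices, and so does an edge update. Every intermediate graph arises from the initial or the final one by splitting vertices, so it is plane. ∎

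Let $G$ be an instance of the splice problem. Form $G^+$ by replacing every half-edge $h$ with the five consecutive half-edges $i,o,h,i',o'$. Here $i,i'$ come from new sources and $o,o'$ lead to new sinks. Only these new vertices are called *leaves*. The poles of $G^+$ are the leaves, all other cells are saddles, and every ray ends at a leaf.

**Definition 3.2.** Let $M$ be a set of leaves, called *protected*. Repeat the following steps as long as possible: delete an edge of an unprotected source or sink, contract an edge of a face that is a pole, or erase the ring of an unprotected pole without edges. The result is the *core* of the graph for $M$.

**Lemma 3.3.**

1. *The core does not depend on the order of the steps. In particular, the core for $M'\subseteq M$ can be computed from the core for $M$.*
2. *The core preserves reachability between protected leaves.*
3. *Suppose the leaves of all half-edges next to a splice are protected. Then the cores of $G^+$ before and after the splice differ only in two links, and the cells at these links are saddles.*

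*Proof.* (1) An edge at a source or sink does not lie on a cyclically directed face. So two available steps either coincide or commute, and the process terminates.

(2) A deleted edge lies on no path between protected leaves, and a contracted edge lies on a directed cycle.

(3) The pendant edges give order at least $2$ to the cells at the spliced corners. These cells never become poles, so the same steps are available in both graphs. ∎

## 4 Structural Properties of Plane Digraphs

Every block has two outermost ports, on the owned links that delimit it. One of them is a SW or NE port, and the other is a SE or NW port. Every port is outermost in exactly one block.

For each edge, draw an *L-segment* from the block of its SW port, through its node, to the block of its NE port. Inside every regular disc, join the two L-segments that end there. The resulting curves between blocks of saddles are the *L-strands*. The remaining curves are closed, and we call them *hidden cycles*. The *R-strands* and their hidden cycles are defined in the same way from the SE and NW ports. We also view a strand as the sequence of edges it passes.

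**Definition 4.1.** Draw every ring of every saddle just inside its cell, with one point for each block and one *arc* for each owned link. These rings and the L-strands form the *L-map*. The same rings and the R-strands form the *R-map*. The faces of the maps are called *regions*. The *diagram* consists of the two maps, the types of all blocks and cells, and the two regions containing each pole.

We write $L(b)$ and $R(b)$ for the two strand ends at a block $b$. By Fact 2.1, the diagram of the core for $M$ has size $O(|M|)$. It does not record how the two maps cross each other.

**Lemma 4.2.** *NW and SE rays avoid the L-map. A region outside the saddles, punctured at its poles, is an annulus. Each of its two* ends *is a boundary walk, an empty ring or a pole. The hidden cycles cut it into annuli that contain one orbit each. The same holds for the R-map with NE and SW rays.*

*Proof.* Cut the sphere along all L-strands and their hidden cycles. Remove the interiors of saddles, poles and regular annuli. Every node falls into a NW half and a SE half. Every link has exactly one port of direction NW or SE, and it stays attached to the halves of that direction at both of its nodes.

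What is left of the cells retracts onto the links. So every piece retracts onto a component of a graph with out-degree one, whose walks are the NW or the SE rays. Such a component has exactly one cycle. (A ring without nodes counts as an orbit.) Regions are chains of these pieces. ∎

### 4.1 Trivial Moves and Peeling

Suppose an edge $e$ is a whole block of a regular disc $c$, and the cell opposite to $c$ at the node of $e$ differs from $c$. A *trivial move* removes $e$ and joins these two cells. A *refinement* is the result of inverse trivial moves. For example, a refinement may subdivide or double an edge, route a vertex block through one new edge, or add a shortcut along a side.

**Lemma 4.3.** *A trivial move preserves the diagram and each map up to isotopy, and the strands only lose $e$. If $H'$ refines $H$, then the core of $H'$ refines the core of $H$.*

*Proof.* By symmetry, let $e=uv$ be the only out-edge of the regular vertex $u$. After the contraction, the outermost in-edges of $u$ inherit the two links at the head of $e$. These in-edges preceded $e$ on its two curves. This proves the first claim.

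For the second claim, let $H=H'/e$ and imitate in $H'$ the steps of Definition 3.2 for $H$. The two graphs stay related by the same move until one of three things happens.

- The merged vertex is an unprotected sink. Then deleting all edges into $v$ and $u$ makes the graphs equal.
- An in-edge of $u$ is contracted. Then $e$ lies on the same cyclic face and can be contracted too.
- The last in-edge of $u$ is deleted. Then $u$ is a source, and $e$ can be deleted.

If none of these happens, the final graph obtained from $H'$ has no unprotected pole. In all cases the claim follows from Lemma 3.3(1). ∎

Let $\sigma$ be an unprotected sink with an in-edge $e=u\sigma$. If $u$ owns both links at the tail of $e$, then $e$ is a whole block of $u$. Otherwise $e$ is a whole side of a face. *Peeling* $\sigma$ means applying the following steps as long as possible.

- If an in-edge admits a trivial move for such a cell, perform the move.
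- Suppose $e$ is a whole side of a regular face $f$ that lies on both sides of $e$. Since $f$ has one top link, $e$ is the only edge at $\sigma$. Delete $e$, erase $\sigma$, and continue with the new pole $f$. We call this a *conversion*.
- If the pole has no edges and borders a regular annulus, erase its ring and continue with the resulting pole.

Peeling preserves the core. It also preserves the diagram. Indeed, a conversion removes the hidden cycle through $e$ and $f$ that surrounds $\sigma$, and merely shortens the other curve through $e$. We note one more property of a conversion. If $f$ keeps some edges, then one of its two orbits existed before. That orbit ran backwards along $f$ and through $e$, and it was not the orbit of a pole or of an empty ring.

A *prong* is a top link of a saddle face or an out-block of a saddle vertex. When peeling ends at a sink $\sigma$, a prong is *stuck* if it is a top link at $\sigma$ or an out-block consisting of one edge into $\sigma$. A stuck prong is joined to $\sigma$ by a curve that crosses neither map, which we call its *spoke*.

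**Lemma 4.4.** *Peeling ends with a stuck prong if and only if the regions of the pole have boundary walks. In that case every edge at the final pole belongs to a stuck prong, and the types of the arcs on the two walks determine the kind of the final pole. A stuck prong is reached without a conversion if and only if no hidden cycle separates the pole from its walks.*

*Proof.* If the final pole has edges, each of them is a whole block of a saddle and so belongs to a stuck prong. That prong lies on the boundary of both regions. Otherwise the pole borders an empty ring or another pole, and this is the other end of both regions.

The walks of a sink consist of top and west links in the L-map, and of top and east links in the R-map. The other three kinds of poles give the other three combinations. Finally, a conversion requires a hidden cycle around the pole, a stuck prong excludes one, and trivial moves preserve hidden cycles. ∎

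The *weight* of a pole is the total number of arcs on its two walks.

### 4.2 Recognizing Stuck Prongs

A top link is an arc of both maps. We represent an out-block by its west link in the L-map and by its east link in the R-map. A prong is a *candidate* if it lies on both walks of $\sigma$.

For every block fix a *probe*, which is a point next to it inside its saddle. For a candidate $q$, fix one of its blocks and let $y_q$ be the probe of that block. For two candidates $q\ne p$, let $P$ and $Q$ be the parts of the two walks that lead from $q$ to $p$ counterclockwise around $\sigma$. Let $w(q,p)$ be the winding number of the closed curve $P-Q$ at $\sigma$ minus its winding number at $y_q$.

**Lemma 4.5.** *A candidate $q$ is stuck if and only if $w(q,p)=0$ for all other candidates $p$.*

*Proof.* We may assume that $\sigma$ has been peeled. Push $P$ and $Q$ slightly into their regions. If $q$ is stuck, both paths leave its spoke on the same side and never meet it again. The spoke therefore joins $y_q$ to $\sigma$ without crossing $P-Q$, and $w(q,p)=0$.

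Suppose $q$ is not stuck. By Lemma 4.2, its NW ray $\alpha$ and its NE ray $\beta$ reach $\sigma$ inside the two regions. Stop them there. The last edge $e$ of $\alpha$ is leftmost in its out-block. Hence either $e$ is a stuck out-block, or $e$ is a whole side of a saddle face on its right. Let $p$ be the corresponding stuck prong.

Walk from $y_q$ along the left of $\alpha$, and cross $\alpha$ at $e$ to reach $y_p$. A leftmost path can cross another directed path only from the right of that path to its left. So each crossing of our walk with $\beta$ raises the winding number of $\beta-\alpha$ by one, and so does the final crossing with $\alpha$. Thus $\beta-\alpha$ has different winding numbers at $y_q$ and $y_p$.

Both regions are discs without probes. In them, $P$ and $Q$ are homotopic to $\alpha$ and $\beta$, each followed by the spoke of $p$. So $P-Q$ also has different winding numbers at $y_q$ and $y_p$. As in the first paragraph, its winding numbers at $y_p$ and $\sigma$ are equal. Hence $w(q,p)\neq0$. ∎

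## 5 Releasing a Leaf

To *release* a leaf is to remove it from the protected set. Let $K$ be the core for $M$, and let $K^-$ be the core for $M\setminus\{\ell\}$. This section presents a procedure, Algorithm 1, whose executions we call *runs*.

**Lemma 5.1.** *Given the outcomes of the tests of Lemma 4.5, Algorithm 1 turns the diagram of $K$ into the diagram of $K^-$. Each of its moves changes $O(1)$ blocks, arcs and strands. Moreover:*

1. *Strands are never cut. Every final strand is a concatenation of original strands, its* constituents, *and of strands created by the run. The surviving edges of a constituent lie on the final strand in their old order.*
2. *An arc on a walk of another leaf stays on a walk of that leaf unless it is modified.*
3. *If $\ell$ has weight $\Delta$, the number of moves is $O(1+\Delta)$. It is also $O(1+V+J-J^-)$, where $V$ is the number of* Transfer *moves and $J,J^-$ are the total orders of the saddles of $K$ and $K^-$.*

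### 5.1 The Moves

A *model* is a plane digraph whose core refines $K^-$. Initially the model is $K$. By Lemma 4.3, we may peel and refine a model freely. We justify each move by an operation on the model. The algorithm performs only the resulting change of the diagram.

**Transfer.** Let $b_2$ be a stuck out-block of a vertex $u$, and let $b_1,b_2,b_3$ be consecutive counterclockwise. Refine so that these blocks are single edges $ru$, $uc$, $lu$ with new regular vertices $r,c,l$. Add the shortcuts $rc$ and $lc$. Then delete $uc$, which the core would lose anyway.

In the diagram, $b_1,b_2,b_3$ are replaced by one in-block $b$. A new face ring appears, with the following sides in counterclockwise order.

| side | $ru$ | $rc$ | $lc$ | $lu$ |
|---|---|---|---|---|
| L-end | $L(b_1)$ | $L(b_2)$ | $L(b_3)$ | new strand to $b$ |
| R-end | new strand to $b$ | $R(b_1)$ | $R(b_2)$ | $R(b_3)$ |

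The top link between $rc$ and $lc$ is stuck.

If the ring of $u$ had order $1$, then $b_1=b_3$, and we first refine this block into two parallel edges. The ring of $u$ becomes empty. The sides $ru$ and $lu$ are then joined by a new L-strand and a new R-strand, which enclose the empty ring.

**Split.** Given two stuck top links, cut $\sigma$ between their corners into two sinks. This does not change the core. In the diagram, the two arcs are cut and reconnected by a band through the regions of $\sigma$. Two rings become one, or one ring becomes two. Each of the two sinks has a stuck top link on the resulting cell.

**Cancel.** Suppose the only stuck prong of $\sigma$ is a top link between sides $b_2$ and $b_3$, and let $b_1,b_2,b_3,b_4$ be consecutive counterclockwise.

First let the ring have order at least $2$. Peel $\sigma$, and add a shortcut along a side if only one in-edge remains. Now $b_2$ and $b_3$ are single edges, they are the only edges at $\sigma$, and the other face between them is regular. Delete both edges and erase $\sigma$. Their tails keep the first edges of $b_1$ and $b_4$, so no pole is created. The diagram changes as follows.

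- Join $R(b_1)$ to $R(b_2)$, and join $L(b_3)$ to $L(b_4)$.
- Give $R(b_3)$ to $b_1$, and give $L(b_2)$ to $b_4$.
- Remove $b_2$, $b_3$ and $\sigma$.

In each map, the region of $\sigma$ is thereby joined to a neighboring region, possibly to itself.

Now let the ring have order $1$. The face is then a regular face with further components of the graph floating in it. Moving these components to any other face at $\sigma$ does not change the core. We temporarily hide them inside $\sigma$. In the diagram, join the two L-ends and the two R-ends, passing the ring on the side of its bottom link. The ring becomes empty and takes the place of $\sigma$ in both regions. There are two cases.

- One of the two walks of $\sigma$ has become a hidden cycle. By Lemma 4.4, peeling leads to a conversion. We put the floating components into the resulting face. The sink is gone, and the diagram is correct as it stands.
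- Both walks remain. We call the empty ring a *hole* and continue to treat it as a sink. By Lemma 4.4, it has a stuck prong.

**Attach.** Given a hole with a stuck top link, put the floating components into the face of that link. In the diagram, the arc is rerouted around the hole and the empty ring is erased. The sink reappears next to the arc.

**Fill.** If the other end of the regions of a pole is an empty ring, erase the pole and the ring. This is justified by Lemma 4.4.

**Suppress.** If a saddle has become regular, erase its rings. If it is a disc, also join its two L-ends and its two R-ends.

In all moves, a strand that closes up becomes a hidden cycle and is dropped.

> **Algorithm 1: Release($\ell$).**
>
> 1. If the regions of $\ell$ have no walks, apply *Fill* and, if possible, *Suppress*, and stop. If the sphere has no saddles, just discard $\ell$.
> 2. Put $\ell$ on a stack of *active* sinks. While the stack is not empty, pop a sink $\sigma$ and do the following.
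>    - While $\sigma$ has a stuck out-block, apply *Transfer*. Suppress the vertex if it becomes regular.
>    - If $\sigma$ is a hole, apply *Attach*.
>    - If $\sigma$ has two or more stuck prongs, apply *Split* and push both sinks. Otherwise apply *Cancel* and push the hole, if there is one.
> 3. Suppress the face of the last *Cancel* if it is regular.

When a sink results from a *Split* or an *Attach*, its next *Split* uses the top link produced by that move. All other choices are made by scanning the L-walk from a reference arc, which each move passes on by a fixed rule. A run is thus determined by its initial reference arc.

*Proof of Lemma 5.1.* All *Split*, *Attach* and *Cancel* moves involve one growing face $x$. We claim that $\operatorname{ind}(x)$ plus the number of active sinks is never positive, where a hole counts as a ring of order $1$. This holds at the start because $x$ is a saddle. *Split* adds a sink and lowers the index. *Attach* does not raise the index. *Cancel* raises it by one exactly when a sink disappears. So $x$ does not end as a pole. A vertex is suppressed as soon as its index reaches $0$. The final model therefore has no unprotected pole. It is its own core, so it has the diagram of $K^-$.

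Claim 1 holds for every move. So does claim 2, since no move divides the region of another leaf.

For claim 3, the walks of active sinks consist of original arcs of the walks of $\ell$ and of new arcs. *Transfer* uses up an out-block on these walks and adds at most two top links. *Cancel* uses up a top link. There are fewer *Split* and *Attach* moves than *Cancel* moves. This gives the first bound. For the second, *Transfer* raises the total order by one, *Cancel* lowers it by one, and no other move raises it. ∎

### 5.2 Sweeps

Suppose $\ell$ peels to a sink with a stuck prong. Its *sweep* deletes the in-edges of unprotected sinks, and erases these sinks, until none is left. The erased vertices and all faces at deleted edges merge into one face $x$. Let $b_y$ be the number of out-blocks of a vertex $y$ that are deleted entirely. By Fact 2.1,
$$\operatorname{ind}(x)=1+\sum_{c}\operatorname{ind}(c)-\sum_{y\text{ surviving}}b_y, \tag{1}$$
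where $c$ ranges over the merged cells other than the initial sink. Since there is a stuck prong, the right-hand side is at most $0$. So the sweep ends in $K^-$.

The next lemma lets the data structure recognize the unchanged parts of a diagram. Suppose some strands $s^-$ of $K^-$ are *paired* with strands $s$ of $K$ such that $s^-\subseteq s$ as edge sets. Call a block $q^-$ of $K^-$ *steady* if both of its strands are paired and the corresponding ends of their partners meet at a block $q$ of the same type.

**Lemma 5.2.** *Suppose $q^-$ and its two neighbors on the ring are steady, and the three corresponding blocks are consecutive. Then Release($\ell$) does not modify $q$, and $q$ ends up as $q^-$.*

*Proof.* If the run stops in step 1, no strand loses an edge and the claim is clear. Otherwise consider the sweep. By Lemma 5.1(1), a paired strand consists of all surviving edges of its partner. Call a prong *alive* if one of its edges survives. Such a prong is never stuck, because everything reachable from a stuck prong is deleted.

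Let $q^-$ be a steady side with last edge $z$, and let $v$ be the head of $z$. One strand of $q^-$ ends with $z$. Its partner continues from $z$ to the owner of a link at $v$.

- Suppose the owner is $v$. Then $v$ lost an out-block and survived, so it was a saddle. The partner ends at an in-block, which has the wrong type.
- Suppose the owner is a regular face. Then the partner continues along the other side of that face. This side leads to $v$ and survives, a contradiction.

So the owner is a saddle face, $q$ is its side ending with $z$, and the top link of $q$ is alive.

Let $q^-$ be a steady in-block of a vertex $v$. All in-edges of $v$ survive, and $v$ was a saddle before the sweep. So the two partners end at the outermost edges of $q^-$. These edges lie in one block $q$. Hence $q$ was not merged with another in-block, and both neighboring out-blocks are alive.

It follows that all prongs containing $q$ or one of its neighbors are alive, in the case of a face. In the case of a vertex, all prongs equal or adjacent to $q$ are alive. No move at a stuck prong can then modify $q$. Its cell is a saddle of $K^-$, so it is not suppressed. ∎

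## 6 The Total Number of Moves

**Lemma 6.1.** *If the $k$ leaves of a core are released in any order, the total number of* Transfer *moves is $O(k\log^2k)$.*

An *incidence* is a pair of a sweep and a saddle $y$ with $b_y\ge1$, and $b_y$ is its *multiplicity*. Here we include the sweeps of all four kinds of poles. Each *Transfer* raises the index of a vertex saddle by one, and no other move of the same run does. So it suffices to bound the sum of all multiplicities. We first deal with large multiplicities.

**Lemma 6.2.** *The sum of $b_y-2$ over the incidences with $b_y\geq3$ is $O(k)$.*

*Proof.* By symmetry, consider only sweeps of sinks. In each sweep choose an out-edge at every erased vertex other than the initial sink $\sigma$. These edges form a tree directed to $\sigma$. For an incidence at $y$, take one edge from each of its $b_y$ deleted blocks and follow the tree until all these paths have merged. The resulting drawing $\Theta$ has $b_y$ faces, which we call *sectors*.

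*Every sector contains a protected leaf.* A sector is bounded by two directed paths from $y$ to some vertex $v$, and $y$ has an in-edge inside it. Erase everything outside the sector. By Fact 2.1, at least two poles remain. The outer face is regular, and the only possible pole on the boundary is $v$. If $\sigma$ lies inside the sector, then the tree path from $v$ enters the sector and $v$ is not a pole. So some pole other than $\sigma$ lies inside.

*For any two incidences there are sectors $A$ and $A'$, one of each, that together contain all leaves.* We show that the later drawing $\Theta'$ can be drawn in the closure of one sector $A$ of the earlier drawing $\Theta$. Everything outside $A$ then lies in one sector $A'$ of $\Theta'$.

Within one sweep, order the incidences so that $y'$ does not lie on $\Theta$. Let $A$ be the sector containing $y'$. A path from $y'$ that meets the boundary of $A$ follows it to $v$. So the paths can leave the closure of $A$ only after all of them have merged.

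Now let $\Theta$ belong to an earlier sweep with face $x$. It lies in $x\cup y$ and crosses no surviving edge. The boundary of each sector meets each of $x$ and $y$ in a connected set. The cells $x$ and $y$ touch, and distinct vertex cells never do. Hence at any later time at most one vertex cell $z$ meets $\Theta$. A curve in $z$ with both ends in one sector can be rerouted inside $z$, along the boundary of that sector, so that it stays in the sector.

If $z=y'$, all paths of $\Theta'$ lie in the sector of their sink. Otherwise they start in the sector of $y'$. They can leave it only through $z$, and in that case all of them merge at $z$. These reroutings can be made for all earlier drawings together, because by induction those drawings do not cross each other.

To finish, call a sector *occupied* while it contains a protected leaf. For each incidence, $b_y-2$ sectors lose their last leaf while at least two other sectors are occupied. A leaf $\ell$ can play this role only once. Suppose it does so for two incidences, and say $\ell\in A$. Then $\ell$ is the only protected leaf in $A$, and all others lie in $A'$. The other incidence thus has at most two occupied sectors, a contradiction. ∎

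*Proof of Lemma 6.1.* By Lemma 6.2, it suffices to count the incidences. Every sweep creates at most one saddle, so $y$ is erased in only $O(k)$ incidences. Consider the remaining ones.

The *mass* of a cell is the number of released leaves that have merged into it. Its *rank* is $\lfloor\log_2\text{mass}\rfloor$, or $-1$ if the mass is $0$. An incidence is *upward* if $y$ has smaller rank than the cell $x$ of the sweep. Otherwise it is *downward*.

We count the downward incidences in which $x$ has rank $r$. Call a cell *heavy* if its mass is at least $2^r$. View all merges as merges of two cells, and partition the heavy cells into connected *districts* as follows.

- When two light cells form a heavy one, it is a new district.
- A light cell that merges with a heavy one joins an adjacent district.
- When two heavy cells merge, their districts are kept.

There are at most $k/2^r$ districts. Their final contact graph is planar, so its degrees sum to at most $6k/2^r$. A cell $x$ of rank $r$ is a single district. The cells $y$ of its downward incidences are distinct heavy cells that touch it, so they give distinct neighbors of that district. Each sweep increases the mass, so a district plays the role of $x$ at most $2^r$ times. This gives at most $6k$ downward incidences for each rank, and $O(k\log k)$ in total.

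Put $|\operatorname{ind}(c)|$ tokens on every saddle $c$, at most $k$ in total. By (1), a sweep moves to $x$ the tokens of the merged cells and $b_y$ tokens of each surviving $y$, and it destroys one token. A token loses rank only in a downward incidence. By Lemma 6.2, this happens $O(k\log k)$ times in total, and each loss is $O(\log k)$. Every upward incidence raises the rank of some token. So there are $O(k\log^2k)$ upward incidences. ∎

## 7 The Dynamic Reachability Data Structure

Let $N$ bound the number of leaves. We rebuild everything after every $N$ operations. Fix $\Delta=C\log^3N$ and $\rho=\Delta^{-C}$ for a large constant $C$. Exponents written as $\Delta^{O(1)}$ do not depend on $C$.

We store $\widetilde O(1)$ diagrams, called *layers*. Layer $0$ is the diagram of $G^+$. Each further layer arises from the previous one by single moves of several runs, made in disjoint places. The following lemma is proved in Section 9.

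**Lemma 7.1.** *The layers can be maintained in $\widetilde O(1)$ amortized time per changed record or move, with the following operations.*

1. *Compute $w(q,p)$ in time $\widetilde O(1)$ per arc of the two walks.*
2. *Count the boundary elements and poles of a region in $\widetilde O(1)$ time, and list them in $\widetilde O(1)$ time each.*
3. *After a change, report all regions of polylogarithmic size whose lists may have changed.*

### 7.1 Levels and Tiers

We maintain sets $M_0\supseteq M_1\supseteq\dots\supseteq M_h$, where $M_0$ is the set of all leaves. *Level* $i$ is the diagram $D_i$ of the core for $M_i$. Every leaf of $M_i\setminus M_{i+1}$ has weight at most $\Delta$ in $D_i$. The runs of these leaves, performed side by side in $O(\Delta)$ layers, turn $D_i$ into $D_{i+1}$.

To keep the runs independent, consider a leaf of weight at most $\Delta$. Its *range* consists of the boundaries of its two regions and all blocks within $O(\Delta)$ steps of them along rings. A saddle is *small* if it has at most $\Delta^5$ blocks and empty rings. The *territory* of the leaf consists of its range, all small saddles that meet the range, and everything within distance three of these in either map. A territory has $\Delta^{O(1)}$ elements. Every walk borders at most one leaf, so every element lies in $\Delta^{O(1)}$ territories.

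We require the leaves released at one level to have disjoint territories. A run assumes that a large saddle never becomes regular. It then works only inside its territory. The other runs leave the curves of this territory unchanged, so they do not affect its tests.

To *build* level $i+1$, sample every leaf of weight at most $\Delta/2$ with probability $\rho$. Release the sampled leaves whose territories meet no other sampled territory. The $O(1)$ leaves of the current operation are exempt. The weights sum to $O(|M_i|)$. So in expectation an $\Omega(\rho)$ fraction of the leaves is released, unless $|M_i|=O(1)$.

The levels are grouped into *tiers* of $\Theta(1/\rho)$ consecutive levels. Tier $\tau$ receives at most $k_\tau=N/2^\tau$ leaves, and the last tier has constant $k_\tau$. A tier is built with fresh randomness, and the build is repeated until at most $k_\tau/4$ leaves remain. By Markov's inequality, each attempt succeeds with probability at least $1/2$.

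An *event* is one of the following.

- A leaf is added to all sets $M_i$. We say that it is *fully protected*.
- A splice is made, where the leaves next to it are fully protected.
- An isolated edge with fully protected leaves is created or removed. This counts once for each of its leaves.

Every update consists of $O(1)$ events. When $k_\tau/4$ events have reached the top of tier $\tau$, this tier and all higher ones are discarded. They are built again once the pending events have been processed. The lifetime of one build attempt is a *phase*.

### 7.2 Processing an Event

We process an event level by level. At level $i$ we have the old diagram, the new diagram, and a pairing of some old strands with new strands that contain them. Paired strands and steady blocks keep their records. If the event protects a leaf that was released at level $i$, we start by removing its run and unpairing the strands of its territory.

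A leaf released at level $i$ is *affected* if its territory contains a changed record, or if a region list used by it has changed. We recompute the weights and territories of the affected leaves.

If some affected leaves now have weight above $\Delta$, or their territories meet those of other released leaves, we *promote* them. That is, we undo the work on the current event, fully protect these leaves by separate events, and start the current event again. Promotions change only higher levels, so an event is restarted at most $h$ times.

Otherwise we recompute the runs of the affected leaves. An old strand of level $i+1$ is paired with a new strand if all of its constituents are paired with constituents of that strand. By Lemma 5.1(1), the new strand then contains the old one, and the pairing is injective. For each affected leaf we try all initial reference arcs. We take one that leaves the fewest strands unpaired, and we prefer the old arc in a tie.

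For the analysis, consider an event that protects a leaf $\ell$. At each level that changes, Release($\ell$) turns the new diagram into the old one. We call this the *comparison run*. It is never executed. Let $d_i$ be its number of moves at level $i$. For the other events, Lemma 3.3(3) shows that only $O(1)$ elements are modified, and we put $d_i=1$.

**Lemma 7.2.** *The procedure is correct. Apart from promotions and rebuilding, an event takes $\widetilde O(1+\sum_id_i)$ time.*

*Proof.* Consider an unaffected leaf. By Lemma 5.2, the comparison run modifies none of the blocks and strands that the stored run uses. The curves in its tests are therefore the same, and the stored run remains valid. After a splice it remains valid because the same operations can be applied to the model.

Let $u_i$ be the number of unpaired old strands at level $i$. The comparison run identifies the old and the new diagram outside $O(d_i)$ elements. This identification agrees with the pairing, because an edge lies on only one strand of each map. So $O(u_i+d_i)$ records of blocks and strands change.

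The modified elements meet $\Delta^{O(1)}d_i$ territories. Every other territory is isomorphic in the two diagrams and gives the same test outcomes. Started at the corresponding arc, the new run is a copy of the old one. With this choice, every unpaired output strand has an unpaired constituent, and the choice we make is at least as good. Each strand is a constituent of at most one strand. Hence
$$u_{i+1}\le u_i+\Delta^{O(1)}(1+d_i).$$

An empty ring is named after the leaf and the step that create it. Call it *misnamed* if the comparison run does not identify it with the ring of the same name. An empty ring is determined by the leaves that it cuts off. A run whose strands and moves are unchanged draws the same curve in both diagrams, so it creates no misnamed ring. The number of misnamed rings thus grows by at most $\Delta^{O(1)}(1+u_i+d_i)$ from level $i$ to level $i+1$.

Both recurrences are additive, and $h=\widetilde O(1)$. The time bound follows from Lemma 7.1. ∎

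**Lemma 7.3.** *Any $U$ updates take $\widetilde O(N+U)$ expected time. With high probability, no large saddle becomes regular in a stored run.*

*Proof.* Fix a level $i$ of tier $\tau$ and a phase. We first show that the numbers $d_i$ sum to $O(k_\tau\log^2N)$ over the phase.

Read backwards, the protections of the phase form a sequence of releases. The leaves next to a splice stay protected for the rest of the phase. By Lemma 3.3(3), omitting the splices therefore changes no multiplicity of an incidence. Isolated edges can be regarded as present throughout. Lemma 6.1 now bounds the number of *Transfer* moves. In Lemma 5.1(3) the terms $J-J^-$ telescope, up to $O(1)$ per event. This proves the bound.

Next we count the promotions at level $i$. For the analysis, prolong the phase by ignoring the promotions at levels $i$ and above in the rule that ends it. The bound just proved still holds. The evolution of $D_i$ is now independent of the sample drawn at level $i$.

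By Lemma 5.1(2), protecting a leaf increases the weights of the other leaves by $O(d_i)$ in total. A splice changes only the walks of the fully protected leaves next to it. So $O(k_\tau\log^2N/\Delta)$ leaves ever go from weight at most $\Delta/2$ to weight above $\Delta$. Each of them was sampled with probability $\rho$.

A territory changes only if it meets a modified element or a small modified saddle. So at most $\Delta^{O(1)}k_\tau\log^2N$ pairs of territories ever meet. Both leaves of such a pair were sampled with probability at most $\rho^2$.

Summing over the $O(1/\rho)$ levels of the tier, a phase has $O(k_\tau\log^2N/\Delta)$ promotions in expectation. Let $A$ be the expected total number of events. Tier $\tau$ has $O(1+A/k_\tau)$ phases in expectation. Hence
$$A\le O(U)+O\!\left(\frac{\log^3N}{\Delta}\right)(N+A),$$
and $A=O(N+U)$ for large $C$. By Lemma 7.2, a phase costs $\widetilde O(k_\tau)$, including its build. This gives the time bound.

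Finally, a range has $O(\Delta^2)$ elements, and an element lies in $O(\Delta)$ ranges. A large saddle therefore has $\Omega(\Delta^2)$ elements of which no two share a range. Each of them independently avoids all sampled ranges with probability at least $1/2$. If three of them do, the cell remains a saddle. A union bound over the polynomially many states finishes the proof. ∎

### 7.3 Answering Queries

To decide whether $u$ reaches $v$, fully protect a source leaf $s$ at $u$ and a sink leaf $t$ at $v$. Then release the other $O(1)$ leaves of $M_h$ one by one, in temporary layers. If $s$ and $t$ lie on different spheres, the answer is no. Otherwise, by Fact 2.1, their sphere has no saddles, and $s,t$ are the two ends of the only region of each map.

The diagram alone does not give the answer, because orbits inside this region may block the way. We therefore *mark* each barrier when it is created, together with the direction in which it cannot be crossed. There are three cases.

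- *Cancel* joins the region of $\sigma$ to itself. By Lemma 4.2, this creates one orbit. A new NW orbit must use the new west link on the side $b_4$, so it has the ring on its left. A new NE orbit has the ring on its right. This determines the forbidden direction.
- *Transfer* creates an empty ring. We mark its two orbits.
- *Suppress* erases an annular face. It cannot be crossed in either direction.

All other new orbits belong to active sinks. An orbit keeps its orientation and stays in its region until the pole of that region is released, and then its mark is dropped. Section 9.3 shows how to inspect the marks between $s$ and $t$ in $\widetilde O(1)$ time.

**Lemma 7.4.** *The leaf $s$ reaches $t$ if and only if no mark between them forbids crossing from $s$ to $t$.*

*Proof.* Every such mark is a directed cut that separates $s$ from $t$. This proves necessity.

For sufficiency, peel $t$ in the final model. There are no saddles, so the peeling continues until it reaches $s$. As long as the pole has not been a source and has not passed an annular face, every vertex incident to it reaches $t$. If this lasts until the end, then $s$ reaches $t$.

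An annular face is marked. So suppose the pole becomes a source. If this happens by a conversion, then one of the two orbits of the source existed before (Section 4.1). That orbit was created by *Cancel*, and its mark forbids entering. If it happens at an annular vertex, then the ring of the source was emptied by *Transfer* or by *Cancel*. In the first case its orbits are marked. In the second case it arose from a conversion, and the previous argument applies. ∎

**Theorem 7.5.** *There is a randomized data structure that processes any online sequence of $q$ planarity-preserving edge insertions, edge deletions and reachability queries on an $n$-vertex planar digraph in $(n+q)\log^{O(1)}n$ expected time. Each answer is correct with high probability. These guarantees also hold against an adaptive adversary.*

*Proof.* We store parallel input edges by their multiplicity, so $N=O(n)$. For a fixed sequence of operations, the claim follows from Lemmas 3.1, 3.3, 7.3 and 7.4. The correct answers depend only on the graph. So, until the first error, an adaptive adversary produces a sequence that is independent of our random choices. ∎

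## 8 Extensions of the Dynamic Reachability Data Structure

**Corollary 8.1.** *In a fully dynamic planar digraph, with $\widetilde O(1)$ expected amortized update time, one can:*

1. *test whether two vertices are strongly connected in $\widetilde O(1)$ expected amortized time;*
2. *answer a reachability query under any $f\ge 1$ edge failures in $\widetilde O(f)$ expected amortized time;*
3. *maintain whether the graph is acyclic.*

*Proof.* The first task takes two queries. For the second, delete the edges, ask the query, and insert them again.

For the third, store an acyclic subgraph and keep the other edges in a queue. After each update, move edges from the queue to the subgraph until the next one would close a cycle, which one query detects. The graph is acyclic if and only if the queue is empty. Every inserted edge is moved at most once. ∎

## 9 Maintaining Winding Numbers and Regions

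It remains to prove Lemma 7.1.

### 9.1 Two Spanning Forests

Consider a plane graph of bounded degree with two spanning forests $T$ and $T'$. Let $a,b,x,y$ be corners of one component. Take the closed walk that follows $T$ from $a$ to $b$ and returns along $T'$. Let $W_{T,T'}(a,b;x,y)$ be its winding number at $x$ minus its winding number at $y$.

**Lemma 9.1.** *Suppose the graph and the forests change arbitrarily, and the graph stays plane. Then $W_{T,T'}$ can be evaluated in $\widetilde O(1)$ time, at an amortized cost of $\widetilde O(1)$ per vertex whose incident edges or their forest membership change.*

*Proof.* First consider two fixed forests $T$ and $U$ that differ in $k$ edges. Contract $T\cap U$ and delete all edges outside $T\cup U$. This preserves $W_{T,U}$ and leaves $O(k)$ edges. A corner is mapped to the small graph by its rank in the Euler tour of $T$.

In the small graph, $W_{T,U}$ is the signed number of edges of the $T$-path from $a$ to $b$ that cross the path from $x$ to $y$ in the dual tree complementary to $U$. After rooting both trees, this is a combination of $O(1)$ orthogonal range counts. So $W_{T,U}$ can be evaluated in $\widetilde O(1)$ time after $\widetilde O(k)$ preprocessing.

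Now keep a stack of $O(\log n)$ snapshots, from the empty graph to the current one, with persistent Euler tours. Each snapshot is stored relative to the previous one. Snapshots are merged as in a binary counter [2]. It suffices to process a snapshot with $k$ changed vertices in $\widetilde O(k)$ time.

Call a *piece* either a changed vertex or a component of the subgraph induced by the unchanged vertices. Only $O(k)$ pieces lie in components with a changed vertex. Queries in other components go directly to the previous snapshot.

In every piece, extend the restrictions of $T$ and $T'$ to spanning trees. Connect the pieces by one common set of edges to obtain spanning forests $U$ and $U'$. This takes $O(k)$ operations on dynamic minimum spanning forests. We have
$$W_{T,T'}=W_{T,U}+W_{U,U'}+W_{U',T'},$$
and the outer terms are covered by the first part. Do the same in the previous snapshot, with the same trees inside the pieces. For four corners of one piece, $W_{U,U'}$ is then equal in both snapshots. We write $W^{\rm old}$ for this value, which is $0$ on a one-vertex piece.

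Root each component at a corner $r$, and put $\lambda(a,x)=W_{U,U'}(a,r;x,r)$. Every query is a signed sum of four such values. The common connecting edges arrange the pieces in a rooted tree.

For a piece $X$ and a corner $z$, let $z_X=z$ if $z$ lies in $X$. Otherwise let $z_X$ be a corner at which the $U$-path from $z$ first reaches $X$. The corners $z$ and $z_X$ lie in the same face of $X$, and the connecting edges cancel. Therefore
$$\lambda(a,x)=\sum_XW^{\rm old}(a_X,r_X;x_X,r_X).$$
Only common ancestors of the pieces of $a$ and $x$ contribute. The terms above the lowest common ancestor $X$ depend only on $X$, and we precompute their sum. Up to terms covered by the first part, the remaining term equals
$$\lambda^{\rm old}(a_X,x_X)-\lambda^{\rm old}(a_X,r_X)-\lambda^{\rm old}(r_X,x_X)+\lambda^{\rm old}(r_X,r_X).$$

We must avoid a branching recursion. Define the *profile* of a corner $z$ to be the list, over all snapshots, of the values $\lambda^{\rm old}(z,r_X)$ and $\lambda^{\rm old}(r_X,z)$, where $X$ is the piece of $z$. With each snapshot, store the profiles of its $O(k)$ roots and corners at connecting edges.

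Each of $a_X$ and $x_X$ is an original argument or a stored corner. So, given the profiles of $a$ and $x$, only $\lambda^{\rm old}(a_X,x_X)$ needs a recursive call. The profile of any corner is computed from the oldest snapshot upwards, with two such chains of calls for each snapshot. A query thus takes $O(\log^2n)$ steps of cost $\widetilde O(1)$. ∎

### 9.2 Winding Numbers in the Layers

Surround every pole, and every block together with its probe, by a small disc called its *site*. A hole uses the probe of one of its former blocks. A pair of drawings of the two maps is *faithful* if, for some embedding of the model, each drawing is isotopic to the true map with all sites fixed. Faithful drawings give the true values $w(q,p)$.

For layer $0$ we use the true maps. We draw each move on top of the previous drawings, separately for L and R.

- For *Transfer*, *Cancel* and *Suppress*, lead the affected strand ends along the ring to one of the affected blocks. Draw all new blocks in a tiny disc around its probe. Strands that must pass around a ring of order $1$ run parallel to it.
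- For *Split* and *Attach*, draw the new arcs through the region of the sink. This region is a disc with one puncture or hole, so the stuck prongs determine the isotopy class of the arcs. Put the new sink in a tiny disc in the site of an incident block.

The new drawings are again faithful. Each new block or pole has a *parent* block. We join the two by an auxiliary edge inside the site, which is the same for L and R. In all earlier drawings, a new site lies in the same face as a fixed point of the parent's site.

For each map, the drawings of layers $j$ and $j+1$ together form a plane graph $O_j$ of bounded degree. It differs from layer $j$ by $O(1)$ edges and crossings per move, so we can maintain it explicitly.

Maintain a spanning forest $F_j$ of the map in every layer. Apply Lemma 9.1 to $O_j$, with one forest extending $F_j$ and the other extending $F_{j+1}$. Apply it also to the union of the two maps of layer $0$, which has $O(1)$ crossings per edge. Each $F_j$ is maintained independently, so changes of the forests do not cascade.

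No move connects blocks that lay in different components of a map. So the ancestors $q_j,p_j$ of two candidates are connected in every lower layer. For the L-map, write $P$ as the sum of

- the difference between $P$ and the forest path of its own layer, which is a sum of fundamental cycles;
- the differences $F_{j+1}[q_{j+1},p_{j+1}]-F_j[q_j,p_j]$, closed up by auxiliary edges;
- the path $F_0[q_0,p_0]$, together with those auxiliary edges.

Write $Q$ in the same way for the R-map. In $P-Q$ the auxiliary edges of the last items cancel, and the two paths of layer $0$ form a closed walk. So $P-Q$ is a sum of closed walks, each in one of our plane graphs. Each of them is handled by Lemma 9.1 and by side tests for fundamental cycles, which compare Euler tour ranks.

For each of the two points $\sigma$ and $y_q$ we also need, in every layer, a corner of the component of $q_j$ that faces the point. Such a corner is known in layer $0$, and for a new site it is known from its parent. Given the corner for layer $j$, we read off one for $O_j$. From there we follow the forest extending $F_{j+1}$ towards $q_{j+1}$. The last edge outside $F_{j+1}$ on this path gives the corner for layer $j+1$. This proves part 1 of Lemma 7.1.

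### 9.3 Regions and Marks

For each map we keep an auxiliary graph, whose edges we call *ties*. It has a node for each pole and for each side of an arc, strand or empty ring, in every layer. The ties are as follows.

- Nodes that are consecutive on a boundary walk are tied. In layer $0$, each leaf is tied to its walk.
- A node is tied to its copy in the next layer. If a move replaces it, it is tied to a new node of the same region.
- When a strand closes up or an annular cell is suppressed, the nodes on its two sides are tied.
- When a move acts on a pole, the ties that lead from the region of that pole to the next layer are omitted. For each resulting region with two new ends, we add a single tie between these ends.

By induction, two nodes of layer $j$ lie in the same region if and only if they are connected by ties of layers at most $j$. For every $j$ we maintain these ties in a dynamic connectivity structure, with the nodes of layer $j$ flagged. This supports counting and listing. The list of a region can change only if the region contains a changed node or an endpoint of a changed tie. We inspect these regions in all layers, before and after the change. This proves parts 2 and 3 of Lemma 7.1.

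Finally, each mark of Section 7.3 is stored on the single tie that crosses its barrier. Later ties only join different regions or nodes of one walk. So a marked tie remains a bridge for as long as its barrier exists. The marks between $s$ and $t$ are therefore the marks on the spanning forest paths from $s$ to $t$ in the two auxiliary graphs. Dynamic trees decide in $\widetilde O(1)$ time whether one of them forbids the direction of travel. ∎
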